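\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dH}{\dot{\mathcal{H}}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Bounded Sobolev Norms]{Bounded Sobolev Norms And Scattering For Semilinear Wave Equations With Rough Localized Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation with power $3\le p<5$ in dimension $3$, with no symmetry assumption. For $p=3$ we prove global well-posedness in $H^s\times H^{s-1}$ for every $s>\frac12$, which is the whole subcritical range. For $3<p<5$ we prove it for $s>s_c+\frac{1-s_c}{2\lfloor p\rfloor}$, where $s_c$ is the critical index. If the data are also supported in a ball, then in the same ranges the Sobolev norms stay bounded for all time and the solution scatters. The main tool is a weighted $L^2$ estimate whose weights are controlled by the energy flux. We combine it with an almost conservation law on Lipschitz hypersurfaces and a conformal inversion.
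\end{abstract}

\maketitle

\section{Introduction}

We are concerned with real or complex solutions on $\R^3$ of
\begin{equation}\label{nlw}
\Box u+|u|^{p-1}u=0,\qquad \Box:=\partial_{tt}-\Delta,\qquad 3\le p<5 .
\end{equation}
We write $u[t]:=(u(t),\partial_tu(t))$, $\HH^s:=H^s\times H^{s-1}$ and $\dH^s:=\dot H^s\times\dot H^{s-1}$. The energy
\[
E(u[t]):=\int_{\R^3}\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\,dx
\]
is conserved, and $C_c^\infty$ data have global $C^2$ solutions \cite{jo}. The scaling
\[
u^\lambda(t,x):=\lambda^{-\frac2{p-1}}u(t/\lambda,x/\lambda)
\]
preserves the equation and the $\dH^{s_c}$ norm, where $s_c:=\frac32-\frac2{p-1}$.

The problem is ill-posed for $s<s_c$ and locally well-posed in $\HH^s$ for $s_c<s<1$ \cite{ls}. In the latter case the solution lies in $C_t\HH^s\cap L^{2(p-1)}_{t,x}$ and depends continuously on the data. The time of existence and the bounds depend only on $\|u[0]\|_{\HH^s}$. Global existence thus reduces to an a priori bound in $\HH^s$, which the energy does not provide when $s<1$.

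Let $\HH^s_R$ be the closure of $C_c^\infty(B(0,R))^2$ in $\HH^s$. For such data Roy \cite{roy} obtained polynomial bounds on the Sobolev norms when
\[
s>s_p:=1-\frac{5-p}{7-p}(1-s_c).
\]
We remove the growth altogether, and we do so in a larger range. Set
\[
\sigma_3:=\frac12,\qquad \sigma_p:=s_c+\frac{1-s_c}{2\lfloor p\rfloor}\quad(3<p<5).
\]

\begin{thm}\label{main}
Let $3\le p<5$ and $\sigma_p<s<1$. Let $u[0]\in\HH^s_R$ with $\|u[0]\|_{\HH^s}\le B$. Then the solution of \eqref{nlw} is global and
\[
\sup_{t\in\R}\|u[t]\|_{\HH^s}+\|u\|_{L^{2(p-1)}(\R\times\R^3)}\le C(p,s,R,B).
\]
Moreover there are free waves $u_\pm$ such that $\|u[t]-u_\pm[t]\|_{\HH^s}\to0$ as $t\to\pm\infty$.
\end{thm}

Global existence does not need the localization.

\begin{thm}\label{gwp}
Let $3\le p<5$ and $\sigma_p<s<1$. For every $u[0]\in\HH^s$ the solution of \eqref{nlw} is global. For $T\ge1$ and $\eta>0$,
\[
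\sup_{|t|\le T}\|(P_{>1}u(t),\partial_tu(t))\|_{\HH^s}\le C(p,s,\eta,\|u[0]\|_{\HH^s})\,T^{\beta+\eta},
\]
where $\beta:=0$ if $p=3$ and $\beta:=\frac{(1-s)(1-s_c)}{2\lfloor p\rfloor(s-\sigma_p)}$ if $p>3$.
\end{thm}

\textit{Comparison with the existing results}.

\begin{itemize}
\item \underline{$p=3$}. For general data, global existence was proved for $s>\frac34$ in \cite{kpv} (see also \cite{gp,bc}) and for $s>\frac{13}{18}$ in \cite{roygen}. To our knowledge the latter range had not been improved. The range $s>\frac12$ is conjectured in \cite{tz}. It is stated again as an expected result by Su and Zhao \cite{sz}, who prove its analogue for the Schr\"odinger equation. Theorem \ref{gwp} proves this conjecture.

For localized data and $s>\frac34$, the bounds of \cite{roy} are
\[
\|(P_{>1}u(T),\partial_tu(T))\|_{\HH^s}^2\lesssim T^{\frac{4(1-s)^2}{(4s-3)(2s-1)}+},\qquad
\|P_{\le1}u(T)\|_{H^s}^2\lesssim T^{1+\frac{1-s}{4s-3}+}.
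\]
Theorem \ref{main} replaces both right-hand sides by constants.

\item \underline{$3<p<5$}. For general data the known range is $s>s_p$ \cite{kpv}. It covers the fraction $\frac{5-p}{7-p}<\frac12$ of the interval $(s_c,1)$, and this fraction tends to $0$ as $p\to5$. Our range covers at least $\frac56$ of the interval. For instance, if $p=4$ then $s_c=\frac{40}{48}$, $\sigma_4=\frac{41}{48}$ and $s_4=\frac{17}{18}$. The two growing bounds of \cite{roy} are again replaced by constants.

\item \underline{Additional hypotheses}. For radial data Dodson reached $s>\frac12$ when $p=3$ \cite{d1}, and then proved scattering in $\dH^{s_c}$ for $3\le p<5$ \cite{d2,d3}. Without symmetry and for $3<p<5$, scattering is known for data in $B^{s_c+3/2}_{1,1}\times B^{s_c+1/2}_{1,1}$ \cite{d4}, a space that does not contain $\HH^s_R$. It is also known under an a priori bound on the critical norm \cite{dlmm}.
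\end{itemize}

\begin{rem}
The norm in Theorem \ref{main} does not tend to zero unless $u=0$: apply Proposition \ref{str} backwards in time. So the rate of growth is optimal. One expects both theorems to hold for all $s\ge s_c$, and we fall short of this. The endpoint $s=\frac12$ for $p=3$ and the range $s_c\le s\le\sigma_p$ for $p>3$ are not treated. The gap for $p>3$ comes from the finite smoothness of the nonlinearity.
\end{rem}

The following notation is used throughout. We identify $\mathbb C$ with $\R^2$ and put $F(z):=|z|^{p-1}z$. Then $|F^{(j)}(z)|\lesssim|z|^{p-j}$ for $j\le p$, and $F$ is a cubic polynomial when $p=3$. If $p>3$, let $m:=\lfloor p\rfloor$. If $p=3$, let $m\ge3$ be any integer such that $s>\frac12+\frac1{4m}$. In both cases
\begin{equation}\label{nu}
\nu:=\frac{1-s}{s-s_c}<2m-1 .
\end{equation}
We also put
\[
\kappa:=2(1-s_c)=\frac{5-p}{p-1},\qquad \theta:=\frac{p-1}{p+1}\in\Big[\frac12,\frac23\Big),\qquad \gamma:=\kappa\theta,\qquad\alpha:=\frac{p-3}{p+1}.
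\]

The letters $L,M,N$ denote dyadic numbers $\ge1$, and $D:=|\nabla|$. The multiplier $P_{\le M}$ has symbol $\varphi(\xi/M)$, where $\varphi$ is smooth, radial, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. We write $P_{>M}:=1-P_{\le M}$, $P_M:=P_{\le M}-P_{\le M/2}$, $u_M:=P_Mu$ and $u_{\le M}:=P_{\le M}u$.

If a pair $g$ is supported in $B(0,\varrho)$ and $0\le\sigma'\le\sigma<1$, then
\begin{equation}\label{supp}
\|g\|_{\dH^{\sigma'}}\lesssim\varrho^{\sigma-\sigma'}\|g\|_{\dH^\sigma},\qquad \|g\|_{\dH^\sigma}\sim_\varrho\|g\|_{\HH^\sigma}.
\end{equation}
Indeed, after scaling to $\varrho=1$, either norm of order $\sigma$ controls $\hat g$ pointwise on the unit ball, and $|\xi|^{-1}\in L^2_{loc}(\R^3)$.

We shall need a coefficient in front of the nonlinearity. This is a smooth function $a$ on $[0,T]\times\R^3$ such that, for some constant $K$,
\begin{equation}\label{coef}
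\begin{gathered}
0<a\le1,\qquad\partial_ta\le0,\qquad|\nabla^ja|\le Ka\quad(j\le m),\\
a(t,x)\le K\langle x-y\rangle^Ka(t,y).
\end{gathered}
\end{equation}
We set $b:=a^{1/(p+1)}$. The case $p=3$ only uses $a=1$. Implicit constants may depend on $p,s,m,K$.

A \emph{graph} is a $1$-Lipschitz function $h$ on $\R^3$. If $h$ takes values in $[0,T]$, we define, with all functions evaluated at $(h(x),x)$,
\begin{gather*}
Q_h(v)^2:=|\nabla v+\partial_tv\nabla h|^2+(1-|\nabla h|^2)|\partial_tv|^2,\\
\EE(v,h):=\int_{\R^3}\frac12Q_h(v)^2+\frac{a|v|^{p+1}}{p+1}\,dx,\qquad \EE(v):=\sup_h\EE(v,h).
\end{gather*}
Thus $\EE(v)$ controls both the energy at each time and the flux through each light cone. For functions on $[0,T]\times\R^3$, extended by zero, we define
\begin{gather*}
\|g\|_{Y_M}^{p+1}:=M^{1-\kappa}\sup_{h\text{ graph}}\iint_{|t-h(x)|\le1/M}|g|^{p+1}\,dx\,dt,\\
\|f\|_{X_M}:=\sup_{\|g\|_{Y_M}\le1}\big\||g|^{\frac{p-1}2}f\big\|_{L^2_{t,x}},\qquad
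\|f\|_{X_M'}:=\sup_{\|f_1\|_{X_M}\le1}\iint|f||f_1| .
\end{gather*}
These norms are monotone in the modulus of the function and invariant under translations in $x$. Hence convolution in $x$ with an $L^1$ kernel is bounded for each of them.

A pair $(q,r)\in(2,\infty]\times[2,\infty)$ is \emph{$\sigma$-admissible} if $\frac1q+\frac1r\le\frac12$ and $\frac1q+\frac3r=\frac32-\sigma$. Let
\[
\SSS^\sigma:=L_t^{\frac2\sigma}L_x^{\frac2{1-\sigma}},\qquad \NN^\sigma:=L_t^{\frac2{1+\sigma}}L_x^{\frac2{2-\sigma}},\qquad Z:=L_t^{q_0}L_x^{r_0},
\]
where $(q_0,r_0):=(\frac{2p}{1+s_c},\frac{2p}{2-s_c})$. The exponents of $\SSS^\sigma$ are $\sigma$-admissible. Those of $Z$ and of $L^{2(p-1)}_{t,x}$ are $s_c$-admissible. Moreover
\begin{equation}\label{hold}
\|Vf\|_{\NN^\sigma}\le\|V\|_{L^2_{t,x}}\|f\|_{\SSS^\sigma},\qquad\|F(f)\|_{\NN^{s_c}}=\|f\|_Z^p .
\end{equation}

We record two standard facts.

\begin{prop}[Strichartz estimates, see \cite{gv,ls}]\label{str}
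Let $0<\sigma<1$, let $(q,r)$ be $\sigma$-admissible and let $V\in L^2_{t,x}$. On any time interval containing $0$,
\[
\sup_t\|f[t]\|_{\dH^\sigma}+\|f\|_{L^q_tL^r_x}\le C(\|V\|_{L^2_{t,x}})\big(\|f[0]\|_{\dH^\sigma}+\|(\Box+V)f\|_{\NN^\sigma}\big).
\]
\end{prop}

The cited estimates are the case $V=0$. The general case follows from \eqref{hold} by splitting the interval into pieces on which $\|V\|_{L^2}$ is small. By finite speed of propagation, the bound in $L^q_tL^r_x$ also holds with all spacetime norms restricted to a truncated backward light cone.

\begin{prop}[Initial mollified energy]\label{init}
Let $\|u[0]\|_{\HH^s}\le B$ and $\lambda\ge1$. Then
\[
E(P_{\le N}u^\lambda[0])^{\frac12}+N^{1-s}\|P_{>N}u^\lambda[0]\|_{\dH^s}\le C(B)\lambda^{s_c-s}N^{1-s}.
\]
\end{prop}

Indeed $\|f\|_{p+1}^{p+1}\lesssim\|f\|_{\dot H^{s_c}}^{p-1}\|\nabla f\|_2^2$, so that $E(P_{\le\lambda N}u[0])\le C(B)(\lambda N)^{2(1-s)}$. The scaling multiplies $E$ by $\lambda^{-\kappa}$ and the $\dH^s$ norm by $\lambda^{s_c-s}$.

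Let us describe the argument. As in the Fourier truncation method \cite{bo} and the $I$-method \cite{ckstt}, we follow the energy of $v=P_{\le N}u$. Summing its increments over short intervals loses a power of $T$. For radial data Dodson \cite{d1} avoided this loss by a long-time Strichartz estimate, proved by induction on the frequency. Su and Zhao \cite{sz} run such an induction for the nonradial Schr\"odinger equation, starting from a crude polynomial bound and using an interaction identity.

We follow the same scheme with a different input. The flux bounds $\int|v|^{p+1}$ on every light cone, and the kernel of the wave propagator concentrates on light cones. We show that, as a consequence, the potential $|v|^{p-1}$ is a small perturbation of $\Box$ at high frequencies, up to a logarithm of $T$. The proof interpolates between an $L^2$ bound and Schur's test. It is in the spirit of the estimates with Morrey--Campanato weights in \cite{rv,ks}.

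The crude bound $\iint|v|^{p+1}\lesssim T$ is then needed only at frequency $1$. Its influence at frequency $N$ is damped by $N^{-m}$, and $m$ is arbitrary when $p=3$. To close the argument we must almost conserve the flux as well as the energy; a mollified flux through one cone already appears in \cite{roy}. Finally, for localized data, a conformal inversion turns the infinite time interval into a finite one. The use of conformal structure for scattering goes back to \cite{st}; see \cite{d2,d4} for rough data.

\section{Proofs of Theorem \ref{main} and Theorem \ref{gwp}}

We state five propositions and deduce the theorems from them. The first one is linear, and is proved in Section \ref{S:lin}.

\begin{prop}[Weighted estimates]\label{lin}
Let $f$ be defined on $[0,T]\times\R^3$, with spatial frequencies in $M/2\le|\xi|\le2M$. Then
\begin{multline*}
\|f\|_{X_M}+M^{-1}\|\partial_tf\|_{X_M}+\sup_t\|f[t]\|_{\dH^{1/2}}+M^{\frac12-s_c}\|f\|_Z\\
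\lesssim\log(2+MT)\big(\|f[0]\|_{\dH^{1/2}}+\|\Box f\|_{X_M'}\big).
\end{multline*}
\end{prop}

The next three propositions share the following setting. The number $N$ is large, $\ep:=(\log N)^{-5}$, $T\le N^{2m-1}$, and $a$ satisfies \eqref{coef}. The function $u$, with $u[\cdot]\in C([0,T];\HH^2)$, solves $\Box u+aF(u)=0$. With $v:=u_{\le N}$ and $w:=u-v$, we assume that
\begin{equation}\label{data}
\EE(v,0)\le\ep^2,\qquad\|w[0]\|_{\dH^s}\le\ep N^{s-1}.
\end{equation}
We put $M_*:=\min(M,N)$, $\Lambda_M:=\log(MN)$, $\delta:=\frac12\min(s-s_c,\frac\kappa{p+1})$, and
\[
n_M:=\|u_M\|_{X_M}+M^{-1}\|\partial_tu_M\|_{X_M},\qquad
e_M:=\begin{cases}N^{-\frac12}(N/M)^m,&M\le N,\\ N^{-\frac12}(N/M)^{s-\frac12},&M\ge N.\end{cases}
\]
Then
\begin{equation}\label{env}
(1+T)^{\frac12}\lesssim e_1,\qquad M^{-m}e_1\le e_M,\qquad\|u_M[0]\|_{\dH^{1/2}}\lesssim\ep e_M\quad(M\ge2).
\end{equation}
The bootstrap hypothesis, with a constant $A\ge1$, is
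\begin{equation}\label{boot}
\EE(v)\le A\ep^2,\qquad n_M\le A\ep\Lambda_Me_M\quad(M\ge2).
\end{equation}
Under this hypothesis the nonlinearity gains a power of $\ep$, as shown in Section \ref{S:non}.

\begin{prop}[Estimates of the nonlinearity]\label{non}
Assume \eqref{boot}. Then, for $M\ge2$,
\begin{align}
\|P_M(aF(u))\|_{X_M'}&\lesssim_A\ep^{\frac32}\Lambda_M(M_*/M)^\delta e_M,\label{N1}\\
\|\nabla^{m-1}(a\,\partial_tF(v))\|_{X_N'}&\lesssim_A\ep^{\frac32}\Lambda_NN^{m-\frac12},\label{N2}\\
\big\|a|\partial_tv|(|u|+|v|)^{p-2}w\big\|_{X_N'}&\lesssim_A\ep^{\frac32}\Lambda_NN^{\frac12},\label{N3}\\
\|w\|_{X_N}&\lesssim_A\ep\Lambda_NN^{-\frac12}.\label{N4}
\end{align}
\end{prop}

In Section \ref{S:flux} these bounds are used to control the energy on all graphs at once.

\begin{prop}[Almost conservation of energy and flux]\label{flux}
Assume \eqref{boot}. Then $\EE(v)\le C\ep^2+C_A\ep^{5/2}\Lambda_N^2$, with $C$ independent of $A$.
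\end{prop}

The bootstrap is closed in Section \ref{S:long}.

\begin{prop}[Long-time bound]\label{long}
If $N\ge N_0(p,s,m,K)$, then
\[
\EE(v)\lesssim\ep^2,\qquad\sup_{t\in[0,T]}\|w[t]\|_{\dH^s}\lesssim\ep N^{s-1},\qquad\|w\|_Z\lesssim1 .
\]
\end{prop}

The last proposition concerns \eqref{nlw} itself. Its proof, in Section \ref{S:dec}, uses Proposition \ref{long} and Theorem \ref{gwp}.

\begin{prop}[Decay for localized data]\label{dec}
There is $c=c(p,s)>0$ such that, if $u[0]\in C_c^\infty(B(0,R))^2$ and $\|u[0]\|_{\HH^s}\le B$, then
\[
\|u\|_{L^{2(p-1)}([t,\infty)\times\R^3)}\le C(p,s,R,B)\langle t\rangle^{-c}\qquad(t\ge0).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{gwp}]
By time reversal, density and the local theory, it suffices to bound solutions with $C_c^\infty$ data for $t\ge0$, in terms of $B:=\|u[0]\|_{\HH^s}$. By \eqref{nu} we may fix $\nu'\in(\nu,2m-1)$. Let $\lambda:=N^{\nu'}$, where $N$ is the least dyadic number such that $N\ge N_1$ and $N^{2m-1-\nu'}\ge T$. We have
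\[
\lambda^{s_c-s}N^{1-s}=N^{-(\nu'-\nu)(s-s_c)}.
\]
So, if $N_1=N_1(B,\nu')$ is large, Proposition \ref{init} shows that $u^\lambda$ satisfies \eqref{data} with $a=1$. We apply Proposition \ref{long} on $[0,\lambda T]$ and undo the scaling. For $0\le t\le T$ this gives
\[
\|P_{\le\lambda N}u[t]\|_{\dH^1}+\|P_{>\lambda N}u[t]\|_{\dH^s}\lesssim\lambda^{1-s_c}\lesssim_{B,\nu'}T^{\frac{\nu'(1-s_c)}{2m-1-\nu'}}.
\]
The left-hand side controls the norm in the theorem. As $\nu'\downarrow\nu$, the exponent tends to
\[
\frac{(1-s)(1-s_c)}{2m(s-s_c)-(1-s_c)}.
\]
This equals $\beta$ when $p>3$. When $p=3$ it tends to $0$ as $m\to\infty$. Finally $\|P_{\le1}u(t)\|_2$ is bounded on $[0,T]$ by integrating $\partial_tu$ in time. Hence the full $\HH^s$ norm is bounded on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We consider $t\ge0$, and begin with data in $C_c^\infty(B(0,R))^2$. Constants may now depend on $R$ and $B$. Apply Proposition \ref{str} with $V=|u|^{p-1}$. By Proposition \ref{dec}, \eqref{supp} and \eqref{hold}, for each $0<\sigma\le s$ we have
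\[
\sup_{t\ge0}\|u[t]\|_{\dH^\sigma}+\|u\|_{\SSS^\sigma}\lesssim_\sigma1,\qquad\|F(u)\|_{\NN^\sigma([t,\infty))}\lesssim_\sigma\langle t\rangle^{-c}.
\]
Let $S(t)$ be the free flow, which is unitary on every $\dH^\sigma$. For $1\le t\le t'\le2t$, the pair
\[
g:=S(-t')u[t']-S(-t)u[t]=-\int_t^{t'}S(-\tau)\big(0,F(u(\tau))\big)\,d\tau
\]
satisfies $\|g\|_{\dH^\sigma}\lesssim_\sigma t^{-c}$. It is supported in $B(0,R+4t)$. Taking $\sigma=\min(c/2,s)$ in \eqref{supp}, we get $\|g\|_{\dH^0}\lesssim t^{-c/2}$.

Summing dyadically, we see that $S(-t)u[t]$ is bounded in $\dH^0\cap\dH^s$ and Cauchy there at the rate $t^{-c/2}$. These bounds depend only on $R$ and $B$. By continuous dependence, \eqref{supp} and Fatou's lemma, they extend to data in $\HH^s_R$, as does Proposition \ref{dec}. Since $\dH^0\cap\dH^s\subset\HH^s$, the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{lin}}\label{S:lin}

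Let $U(t):=e^{\pm itD}\tilde\varphi(D/M)$, where $\tilde\varphi\in C_c^\infty(0,\infty)$ is real. The kernel of $U(t)$ is a multiple of
\[
|x|^{-1}\int_0^\infty\sin(|x|\rho)\,e^{\pm it\rho}\,\tilde\varphi(\rho/M)\,\rho\,d\rho .
\]
Integration by parts, carried out separately for $M|x|\le1$ and $M|x|\ge1$, bounds it by
\begin{equation}\label{ker}
CM^3\langle Mt\rangle^{-1}\langle M(|t|-|x|)\rangle^{-10}.
\end{equation}
Let $\TT f(t):=\int U(t-t')f(t')\,dt'$, where the integral is taken either over $[0,t]$ or over $[0,T]$. Put $\Lambda:=\log(2+MT)$. Let $W_i:=|g_i|^{(p-1)/2}$, where $\|g_i\|_{Y_M}\le1$ for $i=1,2$. We claim that
\begin{equation}\label{key}
\|W_1\TT W_2\|_{L^2_{t,x}\to L^2_{t,x}}\lesssim M\Lambda .
\end{equation}

Write $\TT=\sum_\ell\TT_\ell$, with $\ell\in\{M^{-1},2M^{-1},4M^{-1},\dots\}$. Here $\TT_\ell$ is the part where $\ell/2<|t-t'|\le\ell$, except that the first piece is $|t-t'|\le M^{-1}$. There are $O(\Lambda)$ nonzero pieces. Since $U(t)$ is bounded on $L^2_x$,
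\begin{equation}\label{end0}
\|\TT_\ell\|_{L^2\to L^2}\lesssim\ell .
\end{equation}

Now put $G_i:=|g_i|^{p+1}$, and let $k_\ell(z,z')$ be the kernel of $\TT_\ell$, where $z=(t,x)$. The functions $x\mapsto t_0\pm|x-x_0|$ are graphs. Summing over their translates in time by multiples of $1/M$, we deduce from \eqref{ker} that
\[
\sup_{z'}\int|k_\ell(z,z')|G_1(z)\,dz+\sup_z\int|k_\ell(z,z')|G_2(z')\,dz'\lesssim\frac{M^2}\ell M^{\kappa-1}.
\]
By the Cauchy--Schwarz inequality,
\begin{multline*}
|\langle G_1^{1/2}\TT_\ell G_2^{1/2}f_2,f_1\rangle|^2\\
\le\iint|k_\ell|\,G_1(z)|f_2(z')|^2\,dz\,dz'\cdot\iint|k_\ell|\,G_2(z')|f_1(z)|^2\,dz\,dz'.
\end{multline*}
Therefore
\begin{equation}\label{end1}
\|G_1^{1/2}\TT_\ell G_2^{1/2}\|_{L^2\to L^2}\lesssim M^{1+\kappa}/\ell .
\end{equation}

We apply Stein's interpolation theorem to the family $G_1^{\zeta/2}\TT_\ell G_2^{\zeta/2}$, using \eqref{end0} on $\Re\zeta=0$ and \eqref{end1} on $\Re\zeta=1$. We have $W_i=G_i^{\theta/2}$ and $(1+\kappa)\theta=2-2\theta$. Hence
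\[
\|W_1\TT_\ell W_2\|_{L^2\to L^2}\lesssim\ell^{1-\theta}(M^{1+\kappa}/\ell)^\theta=M(M\ell)^{1-2\theta}\le M,
\]
because $\theta\ge\frac12$. Summing in $\ell$ proves \eqref{key}.

The $TT^*$ argument and \eqref{key} give, for every interval $J\subset[0,T]$,
\begin{equation}\label{hom}
\begin{gathered}
\|U(t)f_0\|_{X_M}\lesssim(M\Lambda)^{\frac12}\|f_0\|_2,\\
\Big\|\int_JU(-t')(W_2f)(t')\,dt'\Big\|_2\lesssim(M\Lambda)^{\frac12}\|f\|_{L^2_{t,x}}.
\end{gathered}
\end{equation}
Combine the second bound with the Strichartz estimate $\|U(t)f_0\|_Z\lesssim M^{s_c}\|f_0\|_2$. Since $q_0>2$, the Christ--Kiselev lemma \cite{ck} applies. For the retarded operator it yields
\[
\|\TT W_2f\|_Z\lesssim M^{s_c}(M\Lambda)^{\frac12}\|f\|_{L^2_{t,x}}.
\]

It remains to remove the weight $W_2$. Suppose that a linear map $\mathcal L$ into a Lebesgue space $\mathcal B$ satisfies $\|\mathcal LW_2f\|_{\mathcal B}\le C_0\|f\|_{L^2}$ for all the above weights $W_2$. Then $\mathcal L^*$ maps the dual Lebesgue space into $X_M$, and so $\mathcal L$ maps $X_M'$ into $\mathcal B$, both with norm at most $C_0$. We apply this to $W_1\TT$, to $\TT$ evaluated at a fixed time, and to $\TT$ with values in $Z$. The result is
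\[
\|\TT f\|_{X_M}+M^{\frac12}\|\TT f\|_{L^\infty_tL^2_x}+M^{\frac12-s_c}\|\TT f\|_Z\lesssim M\Lambda\|f\|_{X_M'}.
\]
In Duhamel's formula the operator $D^{-1}$ contributes a factor $M^{-1}$. The proposition follows from the last estimate and \eqref{hom}. \qed

\section{Proof of Proposition \ref{non}}\label{S:non}

We first collect some elementary properties of the norms.

\begin{lem}
For $f\in L^{p+1}_{t,x}$ we have
\begin{gather}
\|f\|_{X_M}\lesssim\begin{cases}(M/L)^{\gamma/2}\|f\|_{X_L},&L\le M,\\ (L/M)^\alpha\|f\|_{X_L},&L\ge M,\end{cases}\label{cmp}\\
M^{-\alpha}\|f\|_{L^{p+1}_{t,x}}\le\|f\|_{X_M}\lesssim(1+MT)^{\frac\theta2}\|f\|_{L^{p+1}_{t,x}}.\label{leb}
\end{gather}
Let $\beta_i\ge0$ and $\|bg_i\|_{Y_M}\le\mu$. If $\sum\beta_i=p-1$, then
\begin{equation}\label{pr1}
\Big\|af\prod|g_i|^{\beta_i}\Big\|_{X_M'}\le\mu^{p-1}\|f\|_{X_M}.
\end{equation}
If $\sum\beta_i=p$ and in addition $\|bg_i\|_{Y_1}\le\mu'$, then
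\begin{equation}\label{pr2}
\Big\|a\prod|g_i|^{\beta_i}\Big\|_{X_M'}\lesssim\mu^{\frac{p-1}2}(\mu')^{\frac{p+1}2}(1+T)^{\frac12}.
\end{equation}
\end{lem}

\begin{proof}
If $L\le M$, a slab $\{|t-h|\le1/L\}$ is covered by $O(M/L)$ slabs $\{|t-h'|\le1/M\}$. So $\|g\|_{Y_L}^{p+1}\lesssim(M/L)^\kappa\|g\|_{Y_M}^{p+1}$. If $L\ge M$, inclusion of slabs gives $\|g\|_{Y_L}^{p+1}\le(L/M)^{1-\kappa}\|g\|_{Y_M}^{p+1}$. Since $(1-\kappa)\theta=2\alpha$, we get \eqref{cmp}.

For the first inequality in \eqref{leb}, take $g$ proportional to $f$ in the definition of $X_M$ and use $\|f\|_{Y_M}^{p+1}\le M^{1-\kappa}\|f\|_{L^{p+1}}^{p+1}$. The second follows from H\"older's inequality and the bound
\begin{equation}\label{triv}
\|g\|_{L^{p+1}_{t,x}}^{p+1}\lesssim(1+MT)\|g\|_{Y_M}^{p+1},
\end{equation}
which is obtained from constant graphs.

For the last two estimates let $g$ be the geometric mean of the $b|g_i|$ with weights proportional to $\beta_i$. Then $\|g\|_{Y_M}\le\mu$. Since $a\le b^p\le b^{p-1}$, the two functions to be estimated are at most $g^{p-1}|f|$ and $g^{\frac{p-1}2}g^{\frac{p+1}2}$ respectively. We conclude by the Cauchy--Schwarz inequality and by \eqref{triv} with $M=1$.
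\end{proof}

In the rest of this section constants may depend on $A$. Let
\[
\mu_M:=\ep^{\frac2{p+1}}M_*^{-\frac\kappa{p+1}}(M_*/M)^\delta .
\]

\begin{lem}\label{wts}
For all $L,M\ge1$ and $0\le j\le m$,
\[
\|bu\|_{Y_M}\lesssim\mu_M,\qquad\|b\nabla^ju_{\le L}\|_{Y_M}\lesssim L^j\mu_M .
\]
If $L\le N$, then also $\|b\nabla^j\partial_tu_{\le L}\|_{Y_M}\lesssim L^{j+1}\mu_M$.
\end{lem}

\begin{proof}
Let $\|g\|_*:=\sup_h\|g(h(x),x)\|_{L^{p+1}_x}$, the supremum being over graphs with values in $[0,T]$. Slicing a slab into graphs gives
\begin{equation}\label{thin}
\|g\|_{Y_M}\lesssim M^{-\frac\kappa{p+1}}\|g\|_* .
\end{equation}
By \eqref{boot} we have $\|bv\|_*\lesssim\ep^{2/(p+1)}$, and so $\|bv\|_{Y_M}\lesssim\mu_M$.

Next let $L>N$. By \eqref{leb}, both $\|u_L\|_{L^{p+1}}$ and $L^{-1}\|\partial_tu_L\|_{L^{p+1}}$ are $O(L^\alpha\ep\Lambda_Le_L)$. By Bernstein's inequality and \eqref{env}, $\|u_L(0)\|_{p+1}\lesssim L^{\frac1{p+1}+\alpha}\ep e_L$. Therefore
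\[
\int\sup_t|u_L|^{p+1}dx\lesssim\|u_L(0)\|_{p+1}^{p+1}+\iint|u_L|^p|\partial_tu_L|\lesssim L\,(L^\alpha\ep\Lambda_Le_L)^{p+1}.
\]
It follows that
\[
\|u_L\|_{Y_M}^{p+1}\lesssim M^{1-\kappa}\min(1,L/M)(L^\alpha\ep\Lambda_Le_L)^{p+1}.
\]
Since $\alpha+\frac{1-\kappa}{p+1}=s_c-\frac12$ and $\kappa\le1$, this gives
\[
\|u_L\|_{Y_M}\lesssim\min(1,L/M)^{\frac\kappa{p+1}}\,\ep\Lambda_LN^{-\frac\kappa2}(N/L)^{s-s_c}.
\]
Summing over $L>N$, we get $\|w\|_{Y_M}\lesssim\ep\Lambda_NN^{-\kappa/2}(M_*/M)^\delta\lesssim\mu_M$. This proves the first estimate.

By the last condition in \eqref{coef},
\begin{equation}\label{conv}
b\,|k*f|\lesssim(\langle\cdot\rangle^{K/(p+1)}|k|)*(b|f|).
\end{equation}
Taking for $k$ the kernel of $\nabla^jP_{\le L}$ gives the second estimate.

Finally let $L\le N$ and $f:=\nabla^ju_{\le L}$. Then $f=k*v$, where $k$ is $L^j$ times an $L^1$-normalized Schwartz function at scale $1/L$. On a graph $h$ we have $|\partial_tf|\lesssim|\nabla f|+Q_h(f)$. By \eqref{conv}, $\|b\nabla f\|_*\lesssim L^{j+1}\ep^{2/(p+1)}$. Moreover
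\begin{equation}\label{Qconv}
Q_h(k*v)(x)\le\int|k(y)|\,Q_{h(\cdot+y)}(v)(x-y)\,dy,
\end{equation}
so that $\|Q_h(f)\|_2\lesssim L^j\ep$. Bernstein's inequality and the energy bound give $\|Q_h(f)\|_\infty\lesssim L^{j+3/2}\ep$. Hence
\[
\|Q_h(f)\|_{p+1}\lesssim L^{j+3\theta/2}\ep\le L^{j+1}\ep .
\]
We conclude by \eqref{thin}.
\end{proof}

We turn to the proposition. Since $s-\frac12>\alpha$, \eqref{cmp} and \eqref{boot} give
\begin{equation}\label{tail}
\|P_{>M}u\|_{X_M}\lesssim\sum_{L>M}(L/M)^\alpha n_L\lesssim\ep\Lambda_Me_M .
\end{equation}
The case $M=N$ is \eqref{N4}. Because $\theta\ge\frac12$, we have
\begin{equation}\label{mu}
\mu_M^{\frac{p-1}2}\le\ep^{\frac12}M_*^{-\frac\gamma2}(M_*/M)^\delta .
\end{equation}
Thus \eqref{N3} follows from \eqref{pr1}, Lemma \ref{wts} and \eqref{N4}.

To prove \eqref{N1}, put $l:=u_{\le M}$. We have $|F(u)-F(l)|\lesssim(|u|+|l|)^{p-1}|P_{>M}u|$. So the contribution of $a(F(u)-F(l))$ is acceptable, by \eqref{pr1}, \eqref{tail} and \eqref{mu}. For the other part we use
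\[
\|P_M(aF(l))\|_{X_M'}\lesssim M^{-m}\|\nabla^m(aF(l))\|_{X_M'}.
\]
By the chain rule and \eqref{coef}, $|\nabla^m(aF(l))|$ is bounded by finitely many terms of the form
\[
a|l|^{p-j}\prod_{i=1}^j|\nabla^{m_i}l|,\qquad0\le j\le p,\quad m_i\ge1,\quad\sum m_i\le m .
\]
The restriction $j\le p$ holds because either $m\le p$ or $F$ is a cubic polynomial. We telescope the product, viewed as a tensor product:
\[
\prod_i\nabla^{m_i}l=\prod_i\nabla^{m_i}u_{\le1}+\sum_{2\le L\le M}\sum_i\Big(\prod_{i'<i}\nabla^{m_{i'}}u_{\le L/2}\Big)\nabla^{m_i}u_L\Big(\prod_{i'>i}\nabla^{m_{i'}}u_{\le L}\Big).
\]
To the first term, which is the only one when $j=0$, we apply \eqref{pr2}. To the others we apply \eqref{pr1} with $f=\nabla^{m_i}u_L$. By Lemma \ref{wts}, \eqref{cmp} and \eqref{env},
\begin{equation}\label{low}
M^{-m}\|\nabla^m(aF(l))\|_{X_M'}\lesssim\mu_M^{\frac{p-1}2}\ep M^{-m}e_1+\mu_M^{p-1}\sum_{2\le L\le M}(L/M)^{m-\frac\gamma2}n_L .
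\end{equation}
Recall that $L^me_L=e_1$ for $L\le N$, and note that $m-\frac\gamma2>s-\frac12$. Hence the last sum is $O(\ep\Lambda_MM_*^{\gamma/2}e_M)$. By \eqref{mu}, the right-hand side of \eqref{low} is $O(\ep^{3/2}\Lambda_M(M_*/M)^\delta e_M)$. This proves \eqref{N1}.

The expansion of $\nabla^{m-1}(a\,\partial_tF(v))$ has the same form, with $M=N$ and exactly one of the derivatives falling on the factors replaced by $\partial_t$. Both $n_L$ and Lemma \ref{wts} allow one time derivative. So the right-hand side of \eqref{low}, with $M=N$, also bounds $N^{-m}\|\nabla^{m-1}(a\,\partial_tF(v))\|_{X_N'}$. This is \eqref{N2}. \qed

\section{Proof of Proposition \ref{flux}}\label{S:flux}

The function $v$ solves
\[
\Box v+aF(v)=G:=P_{>N}(aF(u))-a\big(F(u)-F(v)\big).
\]
Let $h$ be a graph with values in $[0,T]$. Multiplying by $\partial_tv$ and integrating over $\{0<t<h(x)\}$ gives
\begin{equation}\label{id}
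\EE(v,h)=\EE(v,0)+\iint_{0<t<h(x)}\Big(\partial_ta\,\frac{|v|^{p+1}}{p+1}+\partial_tv\cdot G\Big).
\end{equation}
The sharp cutoff in this identity would destroy the frequency separation between $v$ and $w$. We therefore average over translates of $h$.

Fix an even function $\rho$ on $\R^3$ such that $\int\rho=1$, $\rho\gtrsim\langle y\rangle^{-4}$, and $\hat\rho$ is supported in $|\xi|\le\frac18$. One is obtained by convolving $\langle y\rangle^{-4}$ with a suitable nonnegative band-limited Schwartz function. Let
\[
\rho_N:=N^3\rho(N\cdot),\qquad\chi:=\rho_N*_x\mathbf 1_{\{t<h(x)\}}.
\]
Then $0\le\chi\le1$, and $\chi$ has spatial frequencies at most $N/8$.

We can write $v=k*v$, where $k=N^3k_0(N\cdot)$ with $k_0$ Schwartz. Note that $\langle y\rangle^K|k(y)|\lesssim\rho_N(y)$. By \eqref{conv}, \eqref{Qconv} and Jensen's inequality, followed by \eqref{id} and $\partial_ta\le0$,
\begin{equation}\label{avg}
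\EE(v,h)\lesssim\int\rho_N(y)\,\EE(v,h(\cdot+y))\,dy\le\ep^2+\Big|\iint\chi\,\partial_tv\cdot G\Big| .
\end{equation}
The constant here does not depend on $A$. It remains to show that the last integral is $O_A(\ep^{5/2}\Lambda_N^2)$.

Consider first $P_{>N}(aF(u))$. By the Fourier supports, only $P_{2N}$ and $P_{4N}$ contribute, and $\partial_tv$ may be replaced by $\partial_t(u_{N/2}+u_N)$. By \eqref{cmp}, \eqref{boot} and \eqref{N1}, the contribution is
\[
\lesssim_A\ep\Lambda_NN^{\frac12}\cdot\ep^{\frac32}\Lambda_NN^{-\frac12}.
\]

For the second part of $G$, Taylor's formula and the symmetry of the matrix $F'(v)$ give
\[
\partial_tv\cdot\big(F(u)-F(v)\big)=\partial_tF(v)\cdot w+O\big(|\partial_tv|(|u|+|v|)^{p-2}|w|^2\big).
\]
The error term is acceptable by \eqref{N3} and \eqref{N4}.

The function $\chi w$ has frequencies at least $7N/8$. Hence
\[
\chi w=\sum_{|\iota|=m-1}\partial_x^\iota\big(k_\iota*(\chi w)\big),\qquad\|k_\iota\|_{L^1}\lesssim N^{1-m}.
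\]
Integrating by parts and using \eqref{N2} and \eqref{N4}, we obtain
\[
\Big|\iint a\,\partial_tF(v)\cdot\chi w\Big|\lesssim N^{1-m}\|\nabla^{m-1}(a\,\partial_tF(v))\|_{X_N'}\|w\|_{X_N}\lesssim_A\ep^{\frac52}\Lambda_N^2 .
\]
Taking the supremum over $h$ in \eqref{avg} completes the proof. \qed

\section{Proof of Proposition \ref{long}}\label{S:long}

For $T'\in[0,T]$ let $A(T')$ be the least constant for which the inequalities \eqref{boot} hold on $[0,T']$. Then $A(0)\le1$.

This function is finite and continuous. For the term $\EE(v)$, this follows from \eqref{id}. For the terms $n_M$ we use \eqref{leb}, Bernstein's inequality and the $\HH^2$ regularity of $u$. They show that a time interval $J$ contributes
\[
O_{u,T}\big(|J|^{\frac1{p+1}}M^{2\theta-2}\big)
\]
to $n_M$. Since $2\theta-2<-\frac12$ and $e_M\gtrsim_NM^{-1/2}$, the continuity is uniform in $M$.

Suppose that \eqref{boot} holds on $[0,T']$. We have $\log(2+MT)\lesssim\Lambda_M$ and $\Lambda_M(M_*/M)^\delta\lesssim\log N$. So Proposition \ref{lin}, \eqref{env}, \eqref{N1} and Proposition \ref{flux} give
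\[
n_M\le\big(C+C_A\ep^{\frac12}\log N\big)\ep\Lambda_Me_M,\qquad\EE(v)\le\big(C+C_A\ep^{\frac12}\log^2N\big)\ep^2,
\]
with $C\ge1$ independent of $A$. Fix $A:=4C$. As $\ep^{1/2}\log^2N\to0$, for $N\ge N_0$ we conclude that $A(T')\le A$ implies $A(T')\le A/2$. By continuity, \eqref{boot} holds on $[0,T]$.

Now apply Proposition \ref{lin} and \eqref{N1} to the Duhamel part of each $u_M$ with $M>N$. This gives
\[
\sup_t\|w[t]\|_{\dH^s}\lesssim\ep N^{s-1}+\sum_{M>N}M^{s-\frac12}\ep^{\frac32}\Lambda_M^2(N/M)^\delta e_M\lesssim\ep N^{s-1}.
\]
Applying them to $u_M$ itself gives
\[
\|w\|_Z\lesssim\sum_{M>N}M^{s_c-\frac12}\ep\Lambda_Me_M\lesssim\ep N^{-\frac\kappa2}\log N\lesssim1 .
\]
This proves the proposition. \qed

\section{Proof of Proposition \ref{dec}}\label{S:dec}

By scaling and translation we may assume that $R=1$ and that the data are given at $t=5$. For $t\ge5$ the solution is then $C^2$ and supported in $\{t-|x|\ge4\}$. By Theorem \ref{gwp} and the local theory,
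\begin{equation}\label{fin}
\sup_{5\le t\le17}\|u[t]\|_{\HH^s}+\|u\|_{L^{2(p-1)}([5,17]\times\R^3)}\le C(B).
\end{equation}

On $\{t>|x|\}$ we use the inversion
\[
(\tau,y):=\frac{(-t,x)}{t^2-|x|^2},\qquad\Omega:=\tau^2-|y|^2,\qquad u(t,x)=\Omega\,\phi(\tau,y).
\]
We have $\tau\pm|y|=-(t\pm|x|)^{-1}$ and $dx\,dt=\Omega^{-4}dy\,d\tau$. The equation becomes
\[
\Box\phi+V\phi=0,\qquad V:=\Omega^{p-3}|\phi|^{p-1},
\]
on $\{-\frac16\le\tau<-|y|\}$, a region whose preimage lies in $\{t\ge6\}$. Put
\[
\tau_0:=-\tfrac17,\qquad\Gamma:=\{\tau_0\le\tau<-|y|\}.
\]

\medskip
\textbf{Step 1: the data at $\tau_0$.} We claim that
\begin{equation}\label{tr}
\|\phi[\tau_0]\|_{\HH^s}\le C(B).
\end{equation}
On $\Pi:=[-\frac16,\tau_0]\times\R^3$ the function $\phi$ is supported in $|y|\le\frac3{28}$, and we extend it by zero. The part of the support of $u$ that is mapped to $\Pi$ is a subset of a fixed compact set in $\{6\le t\le16,\ t>|x|\}$.

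By \eqref{fin}, a smooth cutoff of $u$ in time, equal to $u$ on $[6,16]$, is bounded in $H^s(\R^4)$. This space is locally invariant under diffeomorphisms and under multiplication by smooth functions. Hence
\[
\|\phi\|_{L^2_\tau H^s_y(\Pi)}+\|V\|_{L^2(\Pi)}\le C(B).
\]

Let $\zeta(\tau)$ be smooth, equal to $0$ near $-\frac16$ and to $1$ near $\tau_0$. Then
\[
(\Box+V)(\zeta\phi)=2\partial_\tau(\zeta'\phi)-\zeta''\phi=\Box f,
\]
where
\[
f(\tau):=\int_{-1/6}^\tau\Big(2\cos((\tau-\tau')D)(\zeta'\phi)(\tau')-\frac{\sin((\tau-\tau')D)}D(\zeta''\phi)(\tau')\Big)d\tau'.
\]
Minkowski's inequality, \eqref{supp} and Proposition \ref{str} give
\[
\|f\|_{\SSS^s(\Pi)}+\|f[\tau_0]\|_{\dH^s}\le C(B).
\]
The difference $\zeta\phi-f$ has zero data at $\tau=-\frac16$ and solves $(\Box+V)(\zeta\phi-f)=-Vf$. Proposition \ref{str}, \eqref{hold} and \eqref{supp} now yield \eqref{tr}.

\medskip
\textbf{Step 2: a regularized coefficient.} If $p>3$, the coefficient $\Omega^{p-3}$ degenerates on the boundary of $\Gamma$. We modify it in a thin layer.

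Let $N$ be large and $\lambda:=N^{2m-1}\ge N^5$. Choose a smooth nondecreasing function $\omega:\R\to[\frac1{2\lambda},1]$ such that $\omega(z)=z$ on $[\frac1\lambda,\frac12]$ and $|\omega^{(j)}|\lesssim_j\lambda^{j-1}$ for $j\ge1$. Set
\[
a_\lambda(\tau,y):=\big(\omega(-\tau-|y|)\,\omega(-\tau+|y|)\big)^{p-3}.
\]
This expression is even in $|y|$, and hence smooth in $y$. We have
\[
|\omega^{(j)}|\lesssim_j\lambda^j\omega,\qquad\omega(z)\lesssim(1+\lambda|z-z'|)\,\omega(z').
\]
So the dilate $a:=a_\lambda(\cdot/\lambda)$ satisfies \eqref{coef} with $K$ independent of $\lambda$.

Let $\Sigma:=\Gamma\cap\{\tau+|y|>-1/\lambda\}$. Then
\begin{equation}\label{lay}
a_\lambda=\Omega^{p-3}\ \text{ on }\Gamma\setminus\Sigma,\qquad\Omega^{p-3}\lesssim a_\lambda\le\lambda^{3-p}\ \text{ on }\Sigma .
\end{equation}

Let $\psi$ solve $\Box\psi+a_\lambda F(\psi)=0$ on $[\tau_0,0]\times\R^3$, with $\psi[\tau_0]=\phi[\tau_0]\in\HH^2$. It exists in $C_\tau\HH^2$ by the usual subcritical theory, because its energy is nonincreasing. By finite speed of propagation, $\psi=\phi$ on $\Gamma\setminus\Sigma$.

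By \eqref{nu}, \eqref{tr} and Proposition \ref{init}, the function $\psi^\lambda$ satisfies \eqref{data} at its initial time, provided that $N\ge N(B)$. Its time interval has length $\lambda/7\le N^{2m-1}$. So Proposition \ref{long} and Bernstein's inequality give $\psi^\lambda=v+w$, with
\begin{equation}\label{vw}
\EE(v)\lesssim1,\qquad\|v\|_{L^\infty_{t,x}}\lesssim N^{\frac12},\qquad\|w\|_Z\lesssim1 .
\end{equation}
The norm $Z$ is invariant under scaling, and $\Gamma$ is bounded. Hence $\|\psi\|_{Z(\Gamma)}\le C(N)$. If $p=3$, then $\psi=\phi$ on all of $\Gamma$, and we go directly to Step 4.

\medskip
\textbf{Step 3: the layer, for $p>3$.} We first show that
\[
\eta_N:=\lambda^{-\frac{p-3}{p-1}}\big\|a_\lambda|\psi|^p\big\|_{\NN^{s_c}(\Sigma)}
\]
tends to $0$ as $N\to\infty$, uniformly over the data. The norm is invariant under scaling, so we may compute it with $v+w$ on $\lambda\Sigma$. By \eqref{hold}, \eqref{lay} and \eqref{vw}, the contribution of $w$ is $O(\lambda^{3-p})$.

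For $v$ we have $a|v|^p\le\lambda^{-\alpha}|bv|^p$ on $\lambda\Sigma$. Note that $r_0\ge p+1$ and $\frac p{q_0}-\frac p{r_0}=\frac{p-3}{p-1}$. By H\"older's inequality in time, the contribution of $v$ is therefore at most a constant times
\[
\lambda^{-\alpha}\|bv\|_{L^{r_0}_{t,x}(\lambda\Sigma)}^p .
\]
The set $\lambda\Sigma$ lies within distance $1$ in time of a graph. Thus \eqref{vw} gives $\|bv\|_{L^{p+1}(\lambda\Sigma)}\lesssim1$. We interpolate this with the $L^\infty$ bound, and use
\[
p-\frac{p(p+1)}{r_0}=\frac{(3p+1)(p-3)}{4(p-1)}\le\frac54(p-3),\qquad\lambda^{-\alpha}\le N^{-\frac56(p-3)}.
\]
We obtain $\eta_N\lesssim N^{-\frac5{24}(p-3)}$.

The difference $\phi-\psi$ has zero data. By \eqref{lay}, on $\Gamma$ it satisfies
\[
|\Box(\phi-\psi)|\lesssim\mathbf 1_\Sigma\big(a_\lambda|\psi|^p+\lambda^{3-p}|\phi-\psi|^p\big).
\]
For $\varrho>0$ let
\[
d(\varrho):=\lambda^{-\frac{p-3}{p-1}}\|\phi-\psi\|_{Z(\Gamma\cap\{\tau+|y|\le-\varrho\})}.
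\]
This norm is taken over a compact truncated cone. So $d$ is finite and continuous, and $d(1/\lambda)=0$. Proposition \ref{str} and \eqref{hold} give $d\lesssim\eta_N+d^p$. We fix $N=N(B)$ so large that $\eta_N$ is small. By continuity, $d(\varrho)\lesssim\eta_N$ for all $\varrho>0$.

\medskip
\textbf{Step 4: conclusion.} In all cases we now have $\|\phi\|_{Z(\Gamma)}\le C(B)$. Proposition \ref{str} with $\sigma=s_c$ and no potential, together with \eqref{hold} and \eqref{tr}, bounds $\phi$ in $L^{2(p-1)}(\Gamma)$. Hence it bounds $V$ in $L^2(\Gamma)$. A second application, with this potential and $\sigma=s$, gives
\[
\|\phi\|_{L^q(\Gamma)}\le C(B),\qquad q:=\frac8{3-2s}>2(p-1).
\]

For $t_1\ge16$, the inversion maps the part of the support of $u$ in $\{t\ge t_1\}$ into
\[
\Gamma_{t_1}:=\Gamma\cap\{\tau+|y|\ge-1/t_1\},
\]
a set of measure $O(1/t_1)$. By H\"older's inequality,
\[
\iint_{t\ge t_1}|u|^{2(p-1)}\,dx\,dt\le\iint_{\Gamma_{t_1}}\Omega^{2(p-3)}|\phi|^{2(p-1)}\,dy\,d\tau\le C(B)\,t_1^{-1+\frac{2(p-1)}q}.
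\]
Together with \eqref{fin}, this proves the proposition. \qed

\end{document}
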